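\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\ca}{\curvearrowright}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\sA}{\mathscr A}
\newcommand{\sN}{\mathscr N}
\newcommand{\sU}{\mathscr U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Cartan and Regular Amenable Subalgebras in Crossed Products by Weakly Amenable Groups}
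\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the weakly amenable groups $\Ga$ for which every regular amenable subalgebra of every tracial cocycle crossed product $\P\rtimes\Ga$ intertwines into $\P$. This is the property through which Popa and Vaes prove uniqueness of Cartan subalgebras. The only obstruction is a recurrent amenable action of $\Ga$ with a large centralizer. It follows that a weakly amenable group is Cartan rigid as soon as its bounded cohomology with mixing coefficients is nonzero in some degree, and that there are Cartan rigid groups which are not properly proximal.
\end{abstract}

\section{Introduction}

A trace preserving action of a countable group $\Ga$ on a tracial von Neumann algebra $\P$ has a crossed product $\P\rtimes\Ga$. The two classical cases are due to Murray and von Neumann \cite{MvN36,MvN43}: the group algebra $\L(\Ga)$, and the algebra $L^\infty(X)\rtimes\Ga$ of a probability measure preserving (pmp) action. If that action is free and ergodic, then $L^\infty(X)$ is a Cartan subalgebra\footnote{A unital von Neumann subalgebra $\A\subset\M$ is \emph{regular} if the group $\sN_\M(\A)$ of unitaries normalizing $\A$ generates $\M$. A Cartan subalgebra is a regular maximal abelian subalgebra.} of a II$_1$ factor. When it is the only one up to unitary conjugacy, the factor remembers the orbit equivalence relation. The group $\Ga$ is called \emph{$\C$-rigid} if this happens for all its free ergodic pmp actions \cite{PV11}.

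Deciding which groups are $\C$-rigid is a central problem of Popa's deformation/rigidity theory. Voiculescu showed that the free group factors have no Cartan subalgebra \cite{Vo96}, and Ozawa and Popa proved uniqueness for profinite actions of free groups \cite{OP07}. Popa and Vaes then established $\C$-rigidity of free groups, non-elementary hyperbolic groups and their finite direct products \cite{PV11,PV12}, and Ioana treated many amalgamated free products \cite{Io12}. The work of Popa and Vaes rests on weak amenability. Under that assumption, the most general criterion we know of is due to Boutonnet, Ioana and Peterson \cite{BIP18}: weakly amenable \emph{properly proximal} groups are $\C$-rigid. See \cite{CTY26,OTY26} for recent progress on relatively and acylindrically hyperbolic groups.

These are all sufficient conditions. For graph products, Chifan and Kunnawalkam Elayavalli \cite{CK21} obtained a sharp statement. They proved $\C$-rigidity unless the defining graph splits off a single vertex or an infinite dihedral factor, and gave counterexamples of both kinds. In this note we look for the obstruction in general. We identify it for all weakly amenable groups, for the form of $\C$-rigidity that the proofs deliver.

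To state the results we need two definitions. We call $\Ga$ \emph{$\sA$-rigid} if, for every tracial cocycle crossed product $\M=\P\rtimes\Ga$ and every regular amenable subalgebra $\A\subset\M$, we have $\A\prec_\M\P$ in the sense of Popa. Apart from the presence of a $2$-cocycle, this is the form in which $\C$-rigidity is proved in \cite{PV11,PV12}. It is a variant of the $\C$-superrigidity used in \cite{CK21}. If $\Ga$ is $\sA$-rigid, then it is $\C$-rigid by \cite[Theorem A.1]{Po01}, and $\L(\Ga)$ has no diffuse regular amenable subalgebra.

A \emph{coupling} for $\Ga$ is a standard Borel space $\Om$, with commuting actions of $\Ga$ and of another countable group $L$, and with a probability measure $\mu$ such that
\begin{align}
\mu(\ga E)&=\mu(E)\quad\text{for all }\ga\in\Ga\text{ and all }L\text{-invariant }E\subset\Om,\label{b1}\\
\mu(lE)&=\mu(E)\quad\text{for all }l\in L\text{ and all }\Ga\text{-invariant }E\subset\Om.\label{b2}
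\end{align}
The measure $\mu$ need not be quasi-invariant. We always write $\nu$ for a convex combination, with positive weights, of all its $\Ga\times L$-translates. Conditions \eqref{b1} and \eqref{b2} hold, for instance, when both actions are ergodic for $\nu$. The coupling is \emph{amenable} if $\Ga\ca(\Om,\nu)$ is amenable in the sense of Zimmer. It is \emph{recurrent} if
\begin{equation}\label{rec}
\sum_{\ga\in\Ga}\mu(\ga E)<\infty\quad\Longrightarrow\quad\mu(E)=0.
\end{equation}
The model is $\Om=L=\Ga/\La$ for a normal subgroup $\La$. This coupling is amenable when $\La$ is amenable, and recurrent when $\La$ is infinite.

Left and right translations and inversion extend to the Stone--\v Cech compactification $\beta\Ga$. We call a Baire probability measure on $\beta\Ga$ \emph{balanced} if it is invariant under inversion and $\mu(\ga E)=\mu(E)$ for all $\ga\in\Ga$ and all right invariant Baire sets $E$. We call it \emph{recurrent} if it satisfies \eqref{rec}.

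\begin{thm}\label{main}
For a weakly amenable countable group $\Ga$, the following are equivalent.
\begin{enumerate}
\item $\Ga$ is $\sA$-rigid.
\item $\Ga$ has no recurrent amenable coupling.
\item There is no balanced recurrent measure on $\beta\Ga$.
\item If a tracial von Neumann algebra has two cocycle crossed product decompositions $\M=\P_1\rtimes\Ga=\P_2\rtimes\Ga$ with $\P_1,\P_2$ amenable, then $\P_2\prec_\M\P_1$.
\end{enumerate}
The implication $(1)\Rightarrow(2)$ holds for every countable group.
\end{thm}

Thus a question about arbitrary subalgebras of arbitrary crossed products is equivalent to a question about commuting actions on measure spaces. The closest earlier result is \cite[Theorem 1.5]{BIP18}. There the weak compactness theorem of \cite{PV11} is used to produce a left invariant state on an algebra of right invariant functions at infinity, and we follow that idea. The new points are that this state comes from a countably additive, symmetric and recurrent measure, and that these extra properties make the argument reversible.

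Theorem \ref{main} brings the tools of ergodic theory to bear on the Cartan problem. Popa and Vaes conjectured that a nonzero $\ell^2$-Betti number in any degree implies $\C$-rigidity, and proved this for weakly amenable groups in degree one \cite{PV11}. For weakly amenable groups we obtain the analogue of their conjecture for bounded cohomology, in all degrees.

\begin{cor}\label{bounded}
Let $\Ga$ be weakly amenable. Assume that $H^n_b(\Ga,V)\neq0$ for some $n\geq1$ and some mixing unitary representation $V$, for example $V=\ell^2(\Ga)$. Then $\Ga$ is $\sA$-rigid. In particular, $L^\infty(X)\rtimes\Ga$ has a unique Cartan subalgebra up to unitary conjugacy for every free ergodic pmp action, and $\L(\Ga)$ has no Cartan subalgebra.
\end{cor}

In degree two, and for representations weakly contained in the regular one, results of this type go back to \cite{CS11,CSU11}.

Our criterion is strictly weaker than proper proximality. Groups that are neither inner amenable nor properly proximal were already known \cite{IPR19,Ma26}. To our knowledge, the next theorem gives the first $\C$-rigid group that is not properly proximal.

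\begin{thm}\label{example}
There is a countable group with Cowling--Haagerup constant $1$ which is $\sA$-rigid, hence $\C$-rigid, and which is not properly proximal.
\end{thm}

These results have three limits. Sufficiency in Theorem \ref{main} uses weak amenability. Necessity produces a regular amenable subalgebra over a noncommutative base, and not a second Cartan subalgebra of a group measure space factor. Finally, we do not prove the conjecture on higher $\ell^2$-Betti numbers. For weakly amenable groups, Theorem \ref{main} only reduces it to the question of whether a recurrent amenable coupling forces all these numbers to vanish. The remarks at the end of the paper show what changes without weak amenability.

\section{Preliminaries}

All tracial von Neumann algebras have separable predual, and all unitary representations are on separable Hilbert spaces.

\subsection{Couplings}

We begin with a standard exhaustion lemma.

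\begin{lem}\label{equi}
Let a countable group $K$ act on a $\sigma$-finite measure space, preserving the measure. Let $Y,Y'$ be sets of finite measure which meet every $K$-invariant set in equal measure. Then there is a measurable map $k:Y'\to K$ such that $y\mapsto k(y)y$ is a bijection from $Y'$ onto $Y$, modulo null sets.
\end{lem}

\begin{proof}
Enumerate $K$. At step $n$, use the $n$-th element to match all still unmatched points of $Y'$ that it sends to still unmatched points of $Y$. The two sets left over have disjoint saturations, and they still meet every invariant set in equal measure. Hence both are null.
\end{proof}

Recurrence will be used through the following lemma.

\begin{lem}\label{mixing}
Let $(\Om,\mu,L)$ be a recurrent coupling and let $\pi$ be a mixing unitary representation of $\Ga$ on $V$. Then every measurable $\Ga$-equivariant map $\eta:(\Om,\nu)\to V$ vanishes almost everywhere.
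\end{lem}

\begin{proof}
After discarding an invariant null set, we may assume that $\eta$ is equivariant everywhere. For $v\neq0$ put $E=\{z:\|\eta(z)-v\|<\|v\|/4\}$. If $\ga E\cap E\neq\emptyset$, then $\|\pi(\ga)v-v\|<\|v\|/2$. By mixing, this holds for only finitely many $\ga$. So $\sum_\ga 1_{\ga E}$ is bounded, and the same is true with $gE$ in place of $E$, for any $g\in\Ga\times L$. By \eqref{rec} every $gE$ is $\mu$-null, so $\nu(E)=0$. Countably many such sets $E$ cover $\{\eta\neq0\}$.
\end{proof}

\begin{lem}\label{standard}
Assume that $\Ga$ is weakly amenable and that $\beta\Ga$ carries a balanced recurrent measure. Then $\Ga$ has a recurrent coupling with $L=\Ga$ in which both actions are amenable.
\end{lem}

\begin{proof}
Weakly amenable groups are exact \cite{HK94}, so the left action on $\beta\Ga$ is topologically amenable \cite{Oz00}. This is witnessed by countably many functions in $\ell^\infty(\Ga)$. Choose a separable unital C$^*$-subalgebra $C(\Om)\subset\ell^\infty(\Ga)$ which contains them and is invariant under both translations and under inversion. The left action on $\Om$ is topologically amenable, and inversion conjugates it to the right action. So both actions are amenable for every quasi-invariant measure.

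Let $\mu$ be the image in $\Om$ of the given measure. Borel subsets of $\Om$ pull back to Baire sets, so \eqref{b1} and \eqref{rec} hold. Condition \eqref{b2} follows from \eqref{b1} by inversion.
\end{proof}

\subsection{Intertwining in cocycle crossed products}

We write $\M=\P\rtimes\Ga$, and speak of a \emph{cocycle crossed product}, when the tracial algebra $(\M,\tau)$ is generated by $\P$ and by unitaries $(u_\ga)_{\ga\in\Ga}$ normalizing $\P$, such that $u_e=1$, $u_\ga u_\delta u_{\ga\delta}^*\in\P$, and $E_\P(u_\ga)=0$ for $\ga\neq e$. Every $x\in\M$ has Fourier coefficients $x_\ga=E_\P(xu_\ga^*)$. The formula
$$\Delta(xu_\ga)=xu_\ga\otimes\lambda_\ga\qquad(x\in\P,\ \ga\in\Ga)$$
defines a trace preserving embedding $\Delta:\M\to\M\bar\otimes\L(\Ga)$.

\begin{thm}[\cite{Po03}]\label{popa}
For von Neumann subalgebras $\A,\P$ of a tracial algebra $\M$, the following are equivalent. When they hold, one writes $\A\prec_\M\P$.
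\begin{enumerate}
\item $\A'\cap\langle\M,e_\P\rangle$ contains a nonzero positive element of finite trace.
\item There is no sequence $a_n\in\sU(\A)$ with $\|E_\P(xa_ny)\|_2\to0$ for all $x,y\in\M$.
\end{enumerate}
\end{thm}

If $\M=\P\rtimes\Ga$, a sequence is as in (2) exactly when each of its Fourier coefficients tends to $0$ in $\|\cdot\|_2$. Applying this to $\M$ and to $\M\bar\otimes\L(\Ga)$ gives
\begin{equation}\label{delta}
\Delta(\A)\prec_{\M\bar\otimes\L(\Ga)}\M\otimes1\quad\Longrightarrow\quad\A\prec_\M\P.
\end{equation}

\subsection{Weak amenability and weak compactness}

A group $\Ga$ is \emph{weakly amenable} if there are finitely supported functions on $\Ga$ converging pointwise to $1$ whose Herz--Schur multiplier norms are uniformly bounded \cite{CH89}. The best bound is the Cowling--Haagerup constant $\La_{\rm cb}(\Ga)$. Our main input is the following theorem of Popa and Vaes, which builds on \cite{OP07,Oz10}. We write $\bar u=(u^*)^{\rm op}$.

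\begin{thm}[{\cite[Theorem 5.1]{PV11}}]\label{wc}
Let $\Ga$ be weakly amenable, let $\M$ be tracial, and put $\tM=\M\bar\otimes\L(\Ga)$. Let $\widetilde\A\subset\tM$ be an amenable subalgebra and let $\Q=\sN_{\tM}(\widetilde\A)''$. Then there are a von Neumann algebra $\N\supset\M$, an embedding $\theta:\Q^{\rm op}\to\N\otimes1$ whose range commutes with $\tM$, and a net of normal states $\omega_i$ on $\N\bar\otimes\L(\Ga)$, such that
\begin{enumerate}
\item $\omega_i(x)\to\tau(x)$ for all $x\in\tM$;
\item $\omega_i(a\theta(\bar a))\to1$ for all $a\in\sU(\widetilde\A)$;
\item $\|\omega_i\circ{\rm Ad}(u\theta(\bar u))-\omega_i\|\to0$ for all $u\in\sN_{\tM}(\widetilde\A)$.
\end{enumerate}
\end{thm}

\section{Proofs of the main results}

There are two technical results. The first extracts a measure on $\beta\Ga$ from a regular amenable subalgebra. The second rebuilds such a subalgebra from a coupling.

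\begin{thm}\label{measure}
Let $\Ga$ be weakly amenable and let $\M=\P\rtimes\Ga$ be a cocycle crossed product. Assume that $\A\subset\M$ is regular and amenable, and that $\A\nprec_\M\P$. Then $\beta\Ga$ carries a balanced recurrent measure.
\end{thm}

\begin{proof}
Apply Theorem \ref{wc} to $\widetilde\A=\Delta(\A)$. Since $\A$ is regular, $\Delta(\M)\subset\Q$. Represent $\N\bar\otimes\L(\Ga)$ in standard form on $\mathcal H=L^2(\N)\otimes\ell^2(\Ga)$, with conjugation $J=J_\N\otimes J_\Ga$. Let $\xi_i$ be the vector in the positive cone that implements $\omega_i$.

Let $\mathcal K$ be the ultrapower of $\mathcal H$ along a cofinal ultrafilter, and put $\xi=(\xi_i)\in\mathcal K$. Both $\mathbb B(\mathcal H)$ and $J$ act on $\mathcal K$, and $J\xi=\xi$. Write $\rho(x)=JxJ$. Theorem \ref{wc} and the Powers--St\o rmer inequality give
\begin{align}
\|x\xi\|=\|\rho(x)\xi\|&=\|x\|_2&&(x\in\tM),\label{w1}\\
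a\,\theta(\bar a)\,\xi&=\xi&&(a\in\sU(\widetilde\A)),\label{w2}\\
u\,\theta(\bar u)\,\rho(u)\,\rho(\theta(\bar u))\,\xi&=\xi&&(u\in\sN_{\tM}(\widetilde\A)).\label{w3}
\end{align}
The four algebras $\tM$, $\theta(\Q^{\rm op})$, $\rho(\tM)$ and $\rho(\theta(\Q^{\rm op}))$ commute pairwise.

The algebra $1\otimes\ell^\infty(\Ga)=C(\beta\Ga)$ acts on $\mathcal K$. Let $\Pi$ be its spectral measure on the Baire sets of $\beta\Ga$. Every $\Pi(E)$ commutes with $\mathbb B(L^2(\N))\otimes1$. Uniqueness of the spectral measure gives
$$\lambda_\ga\Pi(E)\lambda_\ga^*=\Pi(\ga E),\qquad\rho(\lambda_\ga)\Pi(E)\rho(\lambda_\ga)^*=\Pi(E\ga^{-1}),\qquad J\Pi(E)J=\Pi(E^{-1}),$$
where $\lambda_\ga$ stands for $1\otimes\lambda_\ga$. Put $\mu(E)=\langle\Pi(E)\xi,\xi\rangle$. This is a probability measure, and it is invariant under inversion because $J\xi=\xi$.

By \eqref{w1}, the map $x\mapsto x\xi$ extends to an isometry $W:L^2(\tM)\to\mathcal K$ which intertwines the left actions of $\tM$. Put $T(E)=W^*\Pi(E)W$. Then
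\begin{equation}\label{translate}
\langle T(E)(w\otimes\lambda_\ga),w\otimes\lambda_\ga\rangle=\mu(\ga^{-1}E)\qquad(w\in\sU(\M),\ \ga\in\Ga).
\end{equation}

\emph{The measure $\mu$ is balanced.} Let $E$ be right invariant. We claim that $T(E)$ commutes with right multiplication by $\Q$. Fix $u\in\sN_{\tM}(\widetilde\A)$ and $x,y\in\tM$. By \eqref{w3} we have $u\xi=S\rho(u^*)\xi$, where $S=\theta(\bar u)^*\rho(\theta(\bar u))^*$. The unitary $S$ lies in $\mathbb B(L^2(\N))\otimes1$, and it commutes with $\tM$ and with $\Pi(E)$. Hence
$$\langle T(E)xu,yu\rangle=\langle\Pi(E)x\rho(u^*)\xi,y\rho(u^*)\xi\rangle.$$
By Kaplansky's theorem there are contractions $v_n$ in the linear span of $\{m\otimes\lambda_\ga:m\in\M,\ \ga\in\Ga\}$ with $\|v_n-u^*\|_2\to0$. As $E$ is right invariant, $\rho(v_n)$ commutes with $\Pi(E)$. Since $\|v_n^*v_n-1\|_2\to0$, two applications of \eqref{w1} give
\begin{align*}
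\langle T(E)xu,yu\rangle&=\lim_n\langle\Pi(E)x\rho(v_n)\xi,y\rho(v_n)\xi\rangle\\
&=\lim_n\langle\Pi(E)x\xi,y\rho(v_n^*v_n)\xi\rangle=\langle T(E)x,y\rangle.
\end{align*}
So $T(E)$ commutes with right multiplication by each such $u$, and these generate $\Q$. This proves the claim. Now $\Delta(u_\ga)=u_\ga\otimes\lambda_\ga$ belongs to $\Q$, so \eqref{translate} yields
$$\mu(\ga^{-1}E)=\langle T(E)\Delta(u_\ga),\Delta(u_\ga)\rangle=\langle T(E)1,1\rangle=\mu(E).$$

\emph{The measure $\mu$ is recurrent.} Let $E$ be a Baire set with $\sum_\ga\mu(\ga E)<\infty$. The operator $T(E)$ commutes with left multiplication by $\M\otimes1$. By \eqref{w2} we have $xa\xi=\theta(\bar a)^*x\xi$ for $x\in\tM$ and $a\in\sU(\widetilde\A)$, so $T(E)$ also commutes with right multiplication by $\widetilde\A$. Therefore $X=J_{\tM}T(E)J_{\tM}$ is a positive element of $\widetilde\A'\cap\langle\tM,e_{\M\otimes1}\rangle$. Computing its trace in the basis $(1\otimes\lambda_\ga)_\ga$ and using \eqref{translate}, we get
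$${\rm Tr}(X)=\sum_\ga\mu(\ga E)<\infty.$$
If $\mu(E)>0$, then $X\neq0$. Theorem \ref{popa} and \eqref{delta} then give $\A\prec_\M\P$, a contradiction.
\end{proof}

\begin{thm}\label{converse}
Let $\Ga$ be any countable group with a recurrent amenable coupling $(\Om,\mu,L)$. Then there is a tracial von Neumann algebra with two cocycle crossed product decompositions
$$\M=\P\rtimes\Ga=\A\rtimes L,$$
such that $\A$ is amenable and $\A\nprec_\M\P$. If the action of $L$ is amenable, then $\P$ is amenable as well.
\end{thm}

\begin{proof}
We first pass to a measure preserving action without creating new invariant sets. Let $\Z\ca(\Sigma,m)$ be the Maharam extension of an ergodic transformation of type III$_1$. It is ergodic and preserves the infinite atomless measure $m$. It commutes with a flow $(\vartheta_t)$ satisfying $m(\vartheta_tS)=e^tm(S)$.

Put $\widetilde\Om=\Om\times\Sigma$ and $\tilde\nu=\nu\times m$. Let $\Z$ act on the second coordinate, and let $g\in\Ga\times L$ act by
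$$g(z,\sigma)=(gz,\vartheta_{-\log c(g,z)}\sigma),\qquad c(g,z)=\frac{d(\nu\circ g)}{d\nu}(z).$$
This defines a $\tilde\nu$-preserving action of $\Ga\times L\times\Z$. Since $\Z\ca\Sigma$ is ergodic, every $\Z$-invariant function on $\widetilde\Om$ is a function on $\Om$. Choose a set $Y\subset\widetilde\Om$ whose fiber over $z$ has measure $\frac{d\mu}{d\nu}(z)$. Then $\tilde\nu(Y\cap(E\times\Sigma))=\mu(E)$ for all $E\subset\Om$.

Let $p=1_Y$ and consider
$$\M=p\big(L^\infty(\widetilde\Om)\rtimes(\Ga\times L\times\Z)\big)p,$$
$$\P=p\big(L^\infty(\widetilde\Om)\rtimes(L\times\Z)\big)p,\qquad\A=p\big(L^\infty(\widetilde\Om)\rtimes(\Ga\times\Z)\big)p.$$
The canonical semifinite trace restricts to a tracial state on $\M$. We denote the canonical unitaries of the crossed product by $s_g$. The action $\Ga\ca\widetilde\Om$ extends an amenable action, so it is amenable, and $L^\infty(\widetilde\Om)\rtimes\Ga$ is injective \cite{Zi78,AD79}. Injectivity passes to crossed products by $\Z$ and to corners, so $\A$ is amenable. The same argument applies to $\P$ when $L$ acts amenably.

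\emph{The two decompositions.} Modulo null sets, an $L\times\Z$-invariant subset of $\widetilde\Om$ has the form $E\times\Sigma$ with $E$ invariant under $L$. For such a set and for $\ga\in\Ga$, condition \eqref{b1} gives
$$\tilde\nu(\ga Y\cap(E\times\Sigma))=\mu(\ga^{-1}E)=\mu(E)=\tilde\nu(Y\cap(E\times\Sigma)).$$
By Lemma \ref{equi} there is a partial isometry $v_\ga\in L^\infty(\widetilde\Om)\rtimes(L\times\Z)$ with $v_\ga^*v_\ga=s_\ga ps_\ga^*$ and $v_\ga v_\ga^*=p$. We take $v_e=p$. Then $u_\ga=v_\ga s_\ga p$ is a unitary in $\M$, and
$$\P u_\ga=u_\ga\P=p\big(L^\infty(\widetilde\Om)\rtimes(L\times\Z)\big)s_\ga p.$$
It follows that $\M=\P\rtimes\Ga$. In the same way, \eqref{b2} gives $\M=\A\rtimes L$.

\emph{No intertwining.} Let $\mathscr G$ be the group of measurable maps $k=(k_\Ga,k_\Z):Y\to\Ga\times\Z$ for which $y\mapsto k(y)y$ is a bijection of $Y$, modulo null sets. Each $k\in\mathscr G$ gives a unitary $a_k=\sum_gs_g1_{\{k=g\}}$ in $\A$. Its Fourier coefficients in $\P\rtimes\Ga$ satisfy $\|(a_k)_\ga\|_2^2=\tilde\nu(\{k_\Ga=\ga\})$.

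Suppose that $\A\prec_\M\P$. By Theorem \ref{popa} there are a finite set $F\subset\Ga$ and $\delta>0$ such that $\tilde\nu(\{k_\Ga\in F\})\geq\delta$ for all $k\in\mathscr G$. Let $\mathscr G$ act unitarily on $L^2(Y,\ell^2(\Ga))$ by
$$(k\cdot\eta)(k(y)y)=\lambda_{k_\Ga(y)}\eta(y).$$
The constant functions $\delta_e$ and $1_F$ satisfy $\langle k\cdot\delta_e,1_F\rangle\geq\delta$ for all $k$. So the vector $\eta$ of minimal norm in the closed convex hull of $\mathscr G\cdot\delta_e$ is nonzero and invariant.

For $g=(\ga,j)\in\Ga\times\Z$, Lemma \ref{equi} applied to $Y\setminus g^{-1}Y$ and $Y\setminus gY$ gives an element of $\mathscr G$ equal to $g$ on $Y\cap g^{-1}Y$. Thus $\eta(gy)=\lambda_\ga\eta(y)$ almost everywhere on that set. We can therefore extend $\eta$ equivariantly to the $\Ga\times\Z$-saturation of $Y$, and by zero to the rest of $\widetilde\Om$. The extension is $\Z$-invariant, so it is a nonzero $\Ga$-equivariant map $\Om\to\ell^2(\Ga)$. This contradicts Lemma \ref{mixing}.
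\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.} Theorem \ref{converse} gives $(1)\Rightarrow(2)$ for every countable group, since $\A$ is regular in $\A\rtimes L$. Lemma \ref{standard} gives $(2)\Rightarrow(3)$, and Theorem \ref{measure} gives $(3)\Rightarrow(1)$. The implication $(1)\Rightarrow(4)$ is immediate. If (3) fails, then Lemma \ref{standard} and Theorem \ref{converse} show that (4) fails. \hfill$\square$

\medskip
\noindent\emph{Proof of Corollary \ref{bounded}.} The argument adapts the induction technique of Monod and Shalom \cite{MS06}. Assume that $\Ga$ is not $\sA$-rigid. By Theorem \ref{measure} and Lemma \ref{standard}, there is a recurrent coupling $(\Om,\mu,L)$ in which both actions are amenable. We show that $H_b^n(\Ga,V)=0$ for all $n$.

Let $\mathcal E=L^\infty(\Om,\nu;V)$, where $\Ga$ acts on $\Om$ and on $V$, and $L$ acts on $\Om$ only. Consider the double complex
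$$C^{p,q}=\ell^\infty(\Ga^{p+1}\times L^{q+1},\mathcal E)^{\Ga\times L}\qquad(p,q\geq0)$$
with the homogeneous differentials. We use \cite[Theorem 5.7.1]{Mo01}: if a countable group $K$ acts amenably on $\Om$ and $Z$ is the dual of a separable Banach $K$-module, then $L^\infty_{w*}(\Om,Z)$ is relatively injective. In particular, it has no bounded cohomology in positive degrees.

For fixed $p$, the complex $C^{p,\bullet}$ computes the bounded cohomology of $L$ with coefficients in
$$\ell^\infty(\Ga^{p+1},\mathcal E)^\Ga\cong L^\infty_{w*}(\Om,\ell^\infty(\Ga^p,V)).$$
So its cohomology is concentrated in degree $0$, where it equals $\ell^\infty(\Ga^{p+1},\mathcal E^L)^\Ga$. Likewise, for fixed $q$ the cohomology of $C^{\bullet,q}$ is concentrated in degree $0$, where it equals $\ell^\infty(L^{q+1},\mathcal E^\Ga)^L$. Computing the cohomology of the total complex in both ways gives
$$H^n_b(\Ga,\mathcal E^L)\cong H^n_b(L,\mathcal E^\Ga).$$
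By Lemma \ref{mixing} we have $\mathcal E^\Ga=0$, so both sides vanish. By \eqref{b1}, integration against $\mu$ is a bounded $\Ga$-equivariant left inverse to the inclusion of the constants $V\subset\mathcal E^L$. Hence $H^n_b(\Ga,V)=0$. \hfill$\square$

\medskip
The proof of Theorem \ref{example} uses the following way of checking condition (3).

\begin{lem}\label{union}
Let $\Ga$ be the union of an increasing sequence of subgroups $\Ga_n$, and let $F\leqslant\Ga_1$ be nonamenable. Assume that, for every $n$,
\begin{enumerate}
\item[(a)] $F\cap h\Ga_nh^{-1}$ is amenable for all $h\in\Ga\setminus\Ga_n$;
\item[(b)] there is $z\in\Ga$ with $\Ga_n\cap z^j\Ga_nz^{-j}=\{e\}$ for all $j\neq0$.
\end{enumerate}
Then there is no balanced recurrent measure on $\beta\Ga$.
\end{lem}

\begin{proof}
Suppose that $\mu$ is such a measure. Recurrence applied to singletons gives $\mu(\Ga)=0$.

We first show that $\mu(\overline{\Ga_n})=0$ for all $n$. The set $E=\bigcup_{k\in\Ga}(\overline{\Ga_n}\setminus\Ga)k$ is right invariant and disjoint from $\Ga$. Take $z$ as in (b). For $j\neq0$ and $k,k'\in\Ga$, the set $z^j\Ga_nk\cap\Ga_nk'$ has at most one element. So the closures of $z^j\Ga_nk$ and $\Ga_nk'$ meet only inside $\Ga$. The sets $z^jE$ are therefore pairwise disjoint. They have the same measure because $\mu$ is balanced, so they are null.

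Subsets of $\Ga/\Ga_n$ correspond to right $\Ga_n$-invariant clopen subsets of $\beta\Ga$. By the previous paragraph, $\mu$ induces a mean $m_n$ on $X_n=(\Ga/\Ga_n)\setminus\{\Ga_n\}$. We claim that $\|fm_n-m_n\|\to0$ for every $f\in F$.

If not, then along a subsequence there are right $\Ga_n$-invariant sets $E_n$ with $\mu(fE_n)-\mu(E_n)\geq\varepsilon>0$. Let $\nu$ be a convex combination, with positive weights, of the two-sided translates of $\mu$. Let $\varphi$ be a weak$^*$ cluster point of $(1_{E_n})$ in $L^\infty(\nu)$. Then $\varphi$ is right $\Ga$-invariant, so it agrees almost everywhere with a right invariant Baire function. But $\int\varphi(f^{-1}x)\,d\mu(x)-\int\varphi\,d\mu\geq\varepsilon$, which contradicts balancedness. This proves the claim.

Any cluster point of $(m_n)$ is thus an $F$-invariant mean on $\bigsqcup_nX_n$. By (a), all stabilizers of this action are amenable. Hence $F$ is amenable, a contradiction.
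\end{proof}

\noindent\emph{Proof of Theorem \ref{example}.} The building block is a group of the kind introduced by Leary and Minasyan \cite{LM21}. Choose $R_a,R_b\in{\rm SO}(3,\mathbb Q)$ which freely generate a free group, for instance the rotations through $\arccos(3/5)$ about two coordinate axes \cite{Sw94}. Let $U=\Z^3$ and form the multiple HNN extension
$$G=\big\langle U,a,b\ \big|\ sus^{-1}=R_su\ \text{ for }s\in\{a,b\},\ u\in U\cap R_s^{-1}U\big\rangle.$$
Then $G=N\rtimes F$, where $F=\langle a,b\rangle$ is free and $N$ is the normal closure of $U$. The group $G$ acts on its Bass--Serre tree $\mathcal T$, which is locally finite. The vertex stabilizers are the conjugates of $U$, so $F$ acts freely. The group $G$ also acts isometrically on $\R^3$, with $U$ acting by translations and $F$ acting faithfully by rotations. We record three facts.

\begin{enumerate}
\item[i)] $\La_{\rm cb}(G)=1$. Indeed, the two actions embed $G$ as a discrete subgroup of ${\rm Isom}(\R^3)\times{\rm Aut}(\mathcal T)$. The first factor is amenable and the second has constant $1$ \cite{Sz91}. The constant $1$ passes to products and to closed subgroups \cite{CH89}. See also \cite{CV15}.
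\item[ii)] For $e\neq x\in N$, the centralizer of $x$ in $F$ is amenable. If $x$ is hyperbolic on $\mathcal T$, this centralizer acts freely on the axis of $x$. Otherwise $x$ is conjugate into $U$, so it acts on $\R^3$ as translation by a nonzero vector. The centralizer fixes that vector, so it embeds in ${\rm SO}(2)$.
\item[iii)] Every $f\in F$ conjugates a finite index subgroup of $U$ onto a finite index subgroup of $U$, preserving the Euclidean norm. This follows by induction on the length of $f$.
\end{enumerate}

We now define groups $\Ga_n\supset F$ together with retractions $r_n:\Ga_n\to F$. Put $\Ga_1=F$. Given $\Ga_n$, let it act through $r_n$ on a new copy $N_n$ of $N$, and put
$$\Ga_n'=N_n\rtimes\Ga_n,\qquad\Ga_{n+1}=\Ga_n'\ast\langle z_n\rangle,\qquad\langle z_n\rangle\cong\Z.$$
Extend $r_n$ to $r_{n+1}$ by sending $N_n$ and $z_n$ to $e$. Let $\Ga=\bigcup_n\Ga_n$.

\emph{$\Ga$ is weakly amenable.} The map $x\ga\mapsto(xr_n(\ga),\ga)$ embeds $\Ga_n'$ into $G\times\Ga_n$. The property $\La_{\rm cb}=1$ passes to subgroups, direct products, increasing unions and, by \cite{RX06}, free products. So i) gives $\La_{\rm cb}(\Ga)=1$.

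\emph{$\Ga$ is $\sA$-rigid.} By Theorem \ref{main} it suffices to check the hypotheses of Lemma \ref{union}. Condition (b) holds with $z=z_n$. For (a), let $h\notin\Ga_n$ and choose $k\geq n$ with $h\in\Ga_{k+1}\setminus\Ga_k$. It is enough to show that $F\cap h\Ga_kh^{-1}$ is amenable. If $h\notin\Ga_k'$, this intersection is trivial, because free factors are malnormal. Otherwise $h\Ga_k=x\Ga_k$ with $e\neq x\in N_k$. The intersection is then the centralizer of $x$ in $F$, and ii) applies.

\emph{$\Ga$ is not properly proximal.} Let $\mathcal Z$ be the algebra of right invariant elements of $(\ell^\infty(\Ga)/c_0(\Ga))^{**}$. By \cite[Theorem 4.3]{BIP18}, $\Ga$ fails to be properly proximal if and only if $\mathcal Z$ has a left invariant state.

Fix $n$, identify $U$ with its copy in $N_n$, and fix a free ultrafilter on $\mathbb N$. For a finite index subgroup $U'\leqslant U$, let $m_{U'}$ be the ultralimit, as $r\to\infty$, of the uniform measures on $\{u\in U':|u|\leq r\}$. This is a state on $\ell^\infty(\Ga)/c_0(\Ga)$, and we extend it normally to the bidual. Counting lattice points shows that $m_U$ is the average of the right translates of $m_{U'}$ by coset representatives of $U'$ in $U$. Hence all the $m_{U'}$ have the same restriction $\psi_n$ to $\mathcal Z$.

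Let $\ga\in\Ga_n$. By iii) there are finite index subgroups $U',U''\leqslant U$ with $\ga m_{U'}=m_{U''}\ga$. Restricting this equality to $\mathcal Z$ gives $\ga\psi_n=\psi_n$. Any weak$^*$ cluster point of $(\psi_n)$ is therefore a left $\Ga$-invariant state on $\mathcal Z$. \hfill$\square$

\medskip
\noindent{\bf Remarks.} Recurrent amenable couplings need not come from amenable normal subgroups. Let $H$ be nontrivial, let $K$ be infinite, and let $\Ga=H^{(K)}\rtimes K$ be the wreath product. Let $\Ga$ and $L=\Ga$ act by left and right translations on $\Om=H^K\rtimes K$. Let $\mu$ be the product measure $\mu_0^{\otimes K}$ on $H^K$, where $\mu_0$ has full support. Both actions are ergodic, by the zero-one law. The left action is free and its orbit equivalence relation is hyperfinite, so it is amenable. It is recurrent because it is ergodic and $\nu$ is atomless. By Theorem \ref{converse}, $\Ga$ is not $\sA$-rigid.

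For these groups one can exhibit a second Cartan subalgebra directly. Take a free ergodic pmp action $H\ca X_0$, and put $\D=L^\infty(X_0)$ and $\N=\D\rtimes H$. The action $\Ga\ca X=X_0^K$ is free and ergodic, and $\M=L^\infty(X)\rtimes\Ga=\N^{\otimes K}\rtimes K$. Choose unitaries $w\in\N$ and $d\in\D$ with $c=\|E_\D(wdw^*)\|_2<1$. The automorphism $\bigotimes_K{\rm Ad}(w)$ commutes with the shift, so it extends to an automorphism $\alpha$ of $\M$.

For finite sets $K_n\subset K$ with $|K_n|\to\infty$, put $a_n=d^{\otimes K_n}$. If $x,y$ are products of finite elementary tensors with elements of $K$, then $\|E_{L^\infty(X)}(x\alpha(a_n)y)\|_2=O(c^{|K_n|})$. By density and Theorem \ref{popa}, the Cartan subalgebras $L^\infty(X)$ and $\alpha(L^\infty(X))$ are not unitarily conjugate.

In particular, $\mathbb F_2\wr\mathbb F_2$ is not $\C$-rigid, although its amenable radical is trivial and it is properly proximal \cite{DK21}. A balanced recurrent measure defines a left invariant state on the algebra $\mathcal Z$ above, so this group satisfies condition (3) of Theorem \ref{main}. Thus $(3)\Rightarrow(1)$ and $(3)\Rightarrow(2)$ fail without weak amenability. We do not know whether (1) and (2) are equivalent for all countable groups.

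\begin{thebibliography}{MvN43}
\small

\bibitem[AD79]{AD79} C. Anantharaman-Delaroche, \emph{Action moyennable d'un groupe localement compact sur une alg\`ebre de von Neumann}, Math. Scand. 45 (1979), 289--304.

\bibitem[BIP18]{BIP18} R. Boutonnet, A. Ioana, J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 445--482.

\bibitem[CK21]{CK21} I. Chifan, S. Kunnawalkam Elayavalli, \emph{Cartan subalgebras in von Neumann algebras associated with graph product groups}, arXiv preprint, 2021.

\bibitem[CS11]{CS11} I. Chifan, T. Sinclair, \emph{On the structural theory of II$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 1--33.

\bibitem[CSU11]{CSU11} I. Chifan, T. Sinclair, B. Udrea, \emph{On the structural theory of II$_1$ factors of negatively curved groups, II: Actions by product groups}, Adv. Math. 245 (2013), 208--236.

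\bibitem[CTY26]{CTY26} I. Chifan, K. Toyosawa, Z. Yang, \emph{Relative biexactness for relative hyperbolic groups and some applications}, arXiv:2608.23991.

\bibitem[CV15]{CV15} Y. Cornulier, A. Valette, \emph{On equivariant embeddings of generalized Baumslag--Solitar groups}, Geom. Dedicata 175 (2015), 385--401.

\bibitem[CH89]{CH89} M. Cowling, U. Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. 96 (1989), 507--549.

\bibitem[DK21]{DK21} C. Ding, S. Kunnawalkam Elayavalli, \emph{Proper proximality among various families of groups}, Groups Geom. Dyn. 18 (2024).

\bibitem[HK94]{HK94} U. Haagerup, J. Kraus, \emph{Approximation properties for group C$^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. 344 (1994), 667--699.

\bibitem[Io12]{Io12} A. Ioana, \emph{Cartan subalgebras of amalgamated free product II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 71--130.

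\bibitem[IPR19]{IPR19} I. Ishan, J. Peterson, L. Ruth, \emph{Von Neumann equivalence and properly proximal groups}, Adv. Math. 438 (2024).

\bibitem[LM21]{LM21} I. Leary, A. Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity}, Geom. Topol. 25 (2021), 1819--1860.

\bibitem[Ma26]{Ma26} X. Ma, \emph{A finitely generated linear group without property (T) that is neither inner amenable nor properly proximal}, arXiv:2609.30158.

\bibitem[Mo01]{Mo01} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem[MS06]{MS06} N. Monod, Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. 164 (2006), 825--878.

\bibitem[MvN36]{MvN36} F. J. Murray, J. von Neumann, \emph{On rings of operators}, Ann. of Math. 37 (1936), 116--229.

\bibitem[MvN43]{MvN43} F. J. Murray, J. von Neumann, \emph{On rings of operators IV}, Ann. of Math. 44 (1943), 716--808.

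\bibitem[OTY26]{OTY26} D. Osin, K. Toyosawa, Z. Yang, \emph{A paradoxical route from hyperbolic geometry to proper proximality}, arXiv:2609.21896.

\bibitem[Oz00]{Oz00} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000), 691--695.

\bibitem[Oz10]{Oz10} N. Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. 52 (2012), 333--344.

\bibitem[OP07]{OP07} N. Ozawa, S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010), 713--749.

\bibitem[Po01]{Po01} S. Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. 163 (2006), 809--899.

\bibitem[Po03]{Po03} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups I}, Invent. Math. 165 (2006), 369--408.

\bibitem[PV11]{PV11} S. Popa, S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. 212 (2014), 141--198.

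\bibitem[PV12]{PV12} S. Popa, S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014), 215--239.

\bibitem[RX06]{RX06} \'E. Ricard, Q. Xu, \emph{Khintchine type inequalities for reduced free products and applications}, J. Reine Angew. Math. 599 (2006), 27--59.

\bibitem[Sw94]{Sw94} S. \'Swierczkowski, \emph{A class of free rotation groups}, Indag. Math. 5 (1994), 221--226.

\bibitem[Sz91]{Sz91} R. Szwarc, \emph{Groups acting on trees and approximation properties of the Fourier algebra}, J. Funct. Anal. 95 (1991), 320--343.

\bibitem[Vo96]{Vo96} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras}, Geom. Funct. Anal. 6 (1996), 172--199.

\bibitem[Zi78]{Zi78} R. J. Zimmer, \emph{Amenable ergodic group actions and an application to Poisson boundaries of random walks}, J. Funct. Anal. 27 (1978), 350--372.

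\end{thebibliography}

\end{document}
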